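# Exact uniform controllability times in the vanishing viscosity limit: variable velocity, two controls, and the critical time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal time for uniform null controllability of $y_t+a(x)y_x+b(x)y=\varepsilon y_{xx}$ as $\varepsilon\to0$, with one boundary control, for every nonvanishing Lipschitz velocity $a$. For inflow control we show that the cost has a finite positive limit at the critical time, given by the Airy kernel. For constant velocity with controls at both ends, or with interior control on a circle, the minimal time is exactly $1+2/\pi$ times the transport time.

## 1. Introduction

### The problem

Let $a$ be real, Lipschitz and nonvanishing on $[0,L]$, and let $b\in L^\infty(0,L)$ be real. Consider
$$y_t+ay_x+by=\varepsilon y_{xx},\qquad y(t,0)=u(t),\quad y(t,L)=0,\quad y(0,\cdot)=y_0. \tag{1}$$
The cost of null control, the uniform time and the transport time are
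$$\mathcal C(T,\varepsilon)=\sup_{\|y_0\|_{L^2}\le1}\inf\{\|u\|_{L^2(0,T)}:y(T)=0\},$$
$$T_{\rm unif}=\inf\{T:\limsup_{\varepsilon\to0}\mathcal C(T,\varepsilon)<\infty\},\qquad T_a=\int_0^L\frac{dx}{|a|}.$$
The problem of finding $T_{\rm unif}$ goes back to Coron and Guerrero [CG] for constant velocity, and to Guerrero and Lebeau [GL] for general velocities and control regions.

### Best previous results

**Constant velocity $a=M$, $b=0$.** After bounds in [CG, G, L1, L2, DE], Koike and Laheurte [KL] proved that $T_{\rm unif}=2L/M$ for $M>0$ and $T_{\rm unif}=(2+2\sqrt2)L/|M|$ for $M<0$. Their proof uses the explicit spectrum and Poisson summation. For $M>0$ they give no blow-up rate below $2L/M$, and they leave open whether the cost is bounded at $T=2L/M$.

**Variable velocity.** One has $T_{\rm unif}<\infty$ by [GL]. The best estimates are the non-matching bounds of Laurent and Léautaud [LL2, Theorems 1.5–1.7], all of which assume that $a^2$ has a single well. Their upper bound also requires $a$ smooth, the well nondegenerate, $a(0)\ne a(L)$ and $b=a'/2$. For $a>0$ it is at least $8\sqrt2\,T_a$. They raise the removal of the single-well assumption as a problem.

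**Two boundary controls, or interior control.** For constant velocity and controls at both ends, the results above give $L/|M|\le T_{\rm unif}\le2L/|M|$. For interior control, [GL] suggested a bound $T_{\rm unif}\le\mathfrak K\,T_{\rm GCC}$, where $T_{\rm GCC}$ is the control time of the inviscid equation. No such universal $\mathfrak K$ exists for general vector fields [LL1].

### New results

Put $V=a^2/4$ and $m=\min V$, and define
$$J(E)=\int_0^L\sqrt{V+E},\qquad d_E(x)=\int_x^L\sqrt{(V-E)_+},$$
$$R(x)=J(0)+J(V(x))-2d_{V(x)}(x).$$
Throughout, $\varepsilon$ is small, and $c,C$ are positive constants independent of $\varepsilon$.

**Theorem 1 (any velocity).**

(i) If $a>0$, then $T_{\rm unif}=2T_a$. More precisely, $\mathcal C(T,\varepsilon)\ge e^{c/\varepsilon}$ for $T<2T_a$, and $\mathcal C(T,\varepsilon)\le e^{-c/\varepsilon}$ for $T>2T_a$.

(ii) If $a<0$, then
$$T_{\rm unif}=\max_{[0,L]}\frac RV\ \ge\ 3T_a .$$
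Moreover, for every $T>2T_a$,
$$\lim_{\varepsilon\to0}\varepsilon\log\mathcal C(T,\varepsilon)=\Lambda(T):=\max_{[0,L]}(R-TV).$$

Let $\kappa(\sigma)$ be the norm of the operator on $L^2(0,\infty)$ with kernel $\operatorname{Ai}(\sigma+r+r')$. Its square is the largest eigenvalue of the Airy kernel on $(\sigma,\infty)$ [TW].

**Theorem 2 (critical window).** Let $a>0$ and $h=\big(12\varepsilon^2\int_0^L|a|^{-5}\big)^{1/3}$. For every $\sigma\in\mathbb R$ we have $0<\kappa(\sigma)<1$, and
$$\lim_{\varepsilon\to0}\mathcal C(2T_a+\sigma h,\varepsilon)=\frac{\kappa(\sigma)}{\sqrt{a(0)\,(1-\kappa(\sigma)^2)}}.$$

The case $\sigma=0$ answers the question left open in [KL]: at the critical time the cost is bounded and does not tend to zero.

**Theorem 3 (two controls).** Let $a=M\neq0$ and $b=0$. Prescribe $y(t,0)=u_0(t)$ and $y(t,L)=u_1(t)$, with cost measured in $L^2(0,T)^2$. Then
$$T_{\rm unif}=\Big(1+\frac2\pi\Big)\frac L{|M|}.$$
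Below this time, steering $y_0=1$ to zero costs at least $e^{c/\varepsilon}$.

Finally, consider $y_t+M\cdot\nabla y-\varepsilon\Delta y=\mathbf 1_\omega F$ with constant $M\ne0$ and cost $\|F\|_{L^2((0,T)\times\omega)}$. Here $T_{\rm GCC}$ is the longest uninterrupted time that a trajectory $x+tM$ spends outside $\omega$.

**Corollary 4.**

(a) On the line or on a circle, let the complement of $\omega$ be a finite union of disjoint compact intervals. Then $T_{\rm unif}=(1+2/\pi)T_{\rm GCC}$.

(b) In $\mathbb R^d$, the same equality holds if the complement of $\omega$ is a slab transverse to $M$. If the complement is any convex body, then $T_{\rm unif}\le(1+2/\pi)T_{\rm GCC}$.

We do not treat two controls with variable velocity, nor the cost exactly at $T_{\rm unif}$ in Theorems 1(ii) and 3.

### Method

A related idea appears in Bastin, Coron and Hayat [BCH], who studied the robustness of feedback laws. The transfer function $G(s)$ of viscous transport converges to a pure delay, but not uniformly in frequency. Its behaviour at frequencies that grow as $\varepsilon\to0$ leaves an effect of order one in the limit. They capture this effect by keeping $G$ exact and using the variable $\sqrt{1+4\varepsilon s}$.

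We also keep $G$ exact, and study $\Theta(s)=G(s)/G(-s)$. The scale $|s|\sim\varepsilon^{-1}$ gives Theorem 1, and the scale $|s|\sim\varepsilon^{-2/3}$ gives Theorem 2. In the square-root variable, Theorem 3 reduces to an explicit Dirichlet problem.

The function $\Theta$ is the Blaschke product used in [KL]. From that paper we also take the reduction to infinite observation time and the use of terms of equal sign when $a<0$. The main new tools are Lemma 6, which needs no spectral gap or explicit eigenfunctions, and the harmonic function of Section 6.

We use standard facts on the Hardy space $H^2$ of $\{\operatorname{Re}s>0\}$ [Ga]:

- The Laplace transform is unitary from $L^2(0,\infty)$ onto $H^2$, and $|H(s)|\le\|H\|(2\operatorname{Re}s)^{-1/2}$.
- Dividing out a Blaschke product of zeros preserves the $H^2$ and $H^\infty$ norms.
- $\int\sup_{\xi>0}|H(\xi+ik)|^2dk\le C\|H\|^2$.

## 2. The transfer function

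### Moments and duality

Let $A(x)=\frac12\int_0^xa$ and $q=b-a'/2$. The substitution $y=e^{A/\varepsilon}w$ turns (1) into
$$\varepsilon w_t+Pw=0,\qquad P=-\varepsilon^2\partial_x^2+V+\varepsilon q .$$
Let $E_k=\varepsilon\lambda_k$, $k\ge1$, be the Dirichlet eigenvalues of $P$, with real orthonormal eigenfunctions $\psi_k$. By the min–max principle,
$$m-\varepsilon\|q\|_\infty\le E_k-(\varepsilon\pi k/L)^2\le C .$$
Put $\alpha_k=\varepsilon\psi_k'(0)$ and $\beta_k=\varepsilon\psi_k'(L)$. Green's formula reads
$$\langle Pw,\psi_k\rangle=E_k\langle w,\psi_k\rangle-\varepsilon\alpha_kw(0)+\varepsilon\beta_kw(L). \tag{2}$$
Hence $u$ steers $y_0=e^{A/\varepsilon}w_0$ to zero if and only if
$$\alpha_kU(\lambda_k)=-\langle w_0,\psi_k\rangle\ \text{ for all }k,\qquad U(s)=\int_0^Te^{st}u(t)\,dt. \tag{3}$$
By duality, $\mathcal C(T,\varepsilon)$ is the supremum of $\|v(T)\|/\|f\|_{L^2(0,T)}$ over finite sums
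$$v(t,x)=e^{-A(x)/\varepsilon}\sum c_ke^{-\lambda_kt}\psi_k(x),\qquad f(t)=\sum c_k\alpha_ke^{-\lambda_kt}. \tag{4}$$
Real and complex coefficients give the same supremum.

Let $\varphi(x,z)$ solve $P\varphi=z\varphi$ with $\varphi(0)=0$ and $\varepsilon\varphi'(0)=1$. Put $D(z)=\varphi(L,z)$. The transfer function from $u$ to $-\varepsilon w_x(t,L)$ is $G(s)=1/D(-\varepsilon s)$.

The function $\varphi(x,\cdot)$ is entire of order $1/2$. Its zeros are simple and are the Dirichlet eigenvalues $\varepsilon\lambda_k(x)$ of $P$ on $(0,x)$. By domain monotonicity, $\lambda_k(x)\ge\lambda_k$. Hadamard's theorem gives
$$\varphi(x,\varepsilon s)=\varphi(x,0)\prod_k\Big(1-\frac s{\lambda_k(x)}\Big),\qquad \Theta(s):=\frac{G(s)}{G(-s)}=\prod_k\frac{\lambda_k-s}{\lambda_k+s}.$$

We have $\psi_k=\alpha_k\varphi(\cdot,E_k)$. Applying (2) to $w=\partial_z\varphi(\cdot,E_k)$ gives $1/\alpha_k=\varepsilon\beta_kD'(E_k)$. Therefore
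$$1/\Theta'(\lambda_k)=\alpha_k\beta_kD(-E_k). \tag{5}$$

### Estimates away from the spectrum

**Lemma 5.** Let $\rho=\sqrt{V(x)-z}$ and $r_\pm=(q\pm\partial_x\rho)/(2\rho)$. Uniformly for $x\in[0,L]$ and $z$ in a compact subset of $\{\operatorname{Re}z<m\}$,
$$\varphi(x,z)=\frac1{2\rho}\,e^{\frac1\varepsilon\int_0^x\rho}\Big(e^{\int_0^xr_+}+O(\varepsilon+e^{-cx/\varepsilon})\Big).$$

*Proof.* The functions $Y_\pm=(\varepsilon\varphi'\pm\rho\varphi)e^{-\frac1\varepsilon\int_0^x\rho}$ satisfy $Y_\pm(0)=1$ and
$$Y_+'=r_+(Y_+-Y_-),\qquad Y_-'=-\frac{2\rho}\varepsilon Y_-+r_-(Y_+-Y_-).$$
The $r_\pm$ are bounded and $\operatorname{Re}\rho\ge c$, so Gronwall's lemma bounds $Y_\pm$. The second equation then gives $Y_-=O(\varepsilon+e^{-cx/\varepsilon})$. The first gives $Y_+=e^{\int_0^xr_+}+O(\varepsilon)$. ∎

In particular, for bounded $E\ge0$,
$$0\le\varphi(x,0)\le Ce^{|A(x)|/\varepsilon},\qquad D(-E)=e^{J(E)/\varepsilon+O(1)}. \tag{6}$$

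On $|z|\le m/2$, the holomorphic function $\log\frac{D(z)}{D(0)}-\frac1\varepsilon\int_0^L(\rho-\sqrt V)$ has bounded real part and vanishes at $0$. By the Borel–Carathéodory inequality it is $O(|z|)$ on $|z|\le m/4$. Also
$$\sqrt{V+z}-\sqrt{V-z}=\frac{2z}{|a|}+\frac{4z^3}{|a|^5}+O(|z|^5).$$
With $h$ as in Theorem 2, it follows that
$$-\log\Theta(s)=2T_as+\tfrac13h^3s^3+O(\varepsilon|s|+\varepsilon^4|s|^5),\qquad|\varepsilon s|\le m/4. \tag{7}$$

Put $\tau(x)=\sum_k1/\lambda_k(x)$ and $\tau=\tau(L)$. Then
$$\tau=T_a+O(\varepsilon),\qquad\tau(x)\ge c(x-\varepsilon). \tag{8}$$
The first relation follows from (7) as $s\to0$. The second holds because $\lambda_k(x)\le C/\varepsilon$ for $k\le x/\varepsilon$.

The next lemma covers all frequencies on two rays.

**Lemma 6.** Let $s=\xi(1\pm i)$ with $\xi>0$, and let $0<x\le L$. Then
$$\frac1{|\Theta(s)|}\max\Big\{1,\ e^{\tau(x)\xi}\,\frac{|\varphi(x,\varepsilon s)|}{\varphi(x,0)}\Big\}\le\exp\big(2\tau\xi-c\min(\varepsilon^2\xi^3,\xi)\big).$$

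*Proof.* Let $g(p)=e^p(1-p+p^2/2)$. This function is positive, and it is increasing because $g'(p)=e^pp^2/2$. Put $p_k=2\xi/\lambda_k$ and $p_k'=2\xi/\lambda_k(x)\le p_k$. Then
$$|1\mp s/\lambda_k|^2=1\mp p_k+p_k^2/2=e^{\mp p_k}g(\pm p_k).$$
Therefore
$$\frac{|\varphi(x,\varepsilon s)|^2}{\varphi(x,0)^2|\Theta(s)|^2}=\prod_ke^{2p_k-p_k'}\,\frac{g(p_k')}{g(p_k)}\,g(-p_k)\le e^{2(2\tau-\tau(x))\xi}\prod_kg(-p_k).$$
The same computation with $p_k'=0$ bounds $|\Theta|^{-2}$. Finally,
$$\log g(-p)=-\int_0^p\frac{r^2\,dr}{2+2r+r^2}\le-c\min(p^3,p),$$
and $p_k\ge c\varepsilon\xi$ for all $k\le1/\varepsilon$. ∎

### A contour formula

For $v,f$ as in (4), put
$$N=\|f\|_{L^2(0,\infty)},\qquad H(s)=\Theta(s)\sum_k\frac{c_k\alpha_k}{\lambda_k-s}.$$
The poles cancel, so $H\in H^2$. Since $|\Theta|=1$ on the imaginary axis, $\|H\|=N$.

Let $\Gamma_r$ be the boundary of $\{\operatorname{Re}s\ge r,\ |\operatorname{Im}s|\le\operatorname{Re}s\}$, oriented upwards. For $0<r<\lambda_1$ and $t>0$, the residue theorem gives
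$$f(t)=\frac1{2\pi i}\int_{\Gamma_r}\frac{e^{-st}H(s)}{\Theta(s)}\,ds,\qquad v(t,x)=\frac{e^{-A(x)/\varepsilon}}{2\pi i}\int_{\Gamma_r}\varphi(x,\varepsilon s)\frac{e^{-st}H(s)}{\Theta(s)}\,ds. \tag{9}$$
The contour can be closed because $H/\Theta$ is rational and $\varphi$ has order $1/2$.

**Proposition 7.** For either sign of $a$ and any $T>2T_a$,
$$N\le2\|f\|_{L^2(0,T)},\qquad|v(T,x)|\le Ne^{-c/\varepsilon}\,e^{-A(x)/\varepsilon}\varphi(x,0).$$

*Proof.* Fix $T'\in(2T_a,T)$. For a small fixed $\delta>0$ we claim that, on $\Gamma_{\delta/\varepsilon}$,
$$\frac{\max\{1,|\varphi(x,\varepsilon s)|/\varphi(x,0)\}}{|\Theta(s)|}\le Ce^{T'\operatorname{Re}s}.$$
On the rays this follows from Lemma 6 and (8). On the vertical segment each factor $|1-s/\lambda_k(x)|$ is at most $1$, and (7) gives $-\log|\Theta|\le(2T_a+C\delta^2)\operatorname{Re}s+C$. This proves the claim.

Since $|H|\le N$ on the contour, (9) gives, for $t\ge T$,
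$$|f(t)|+\frac{|v(t,x)|}{e^{-A(x)/\varepsilon}\varphi(x,0)}\le CN\varepsilon^{-1}e^{-\delta(t-T')/\varepsilon}.$$
In particular $\|f\|_{L^2(T,\infty)}\le N/2$, and both assertions follow. ∎

## 3. Inflow control: proof of Theorem 1(i)

Let $a>0$. By (6), $e^{-A/\varepsilon}\varphi(x,0)\le C$. Proposition 7 therefore gives $\mathcal C(T,\varepsilon)\le e^{-c/\varepsilon}$ for $T>2T_a$.

Now let $T<2T_a$. Let $w_0$ solve $Pw_0=0$ with $w_0(0)=1$ and $w_0(L)=0$. Lemma 5, applied from the endpoint $L$, shows that $y_0=e^{A/\varepsilon}w_0$ is uniformly bounded. By (2), $\langle w_0,\psi_k\rangle=\alpha_k/\lambda_k$.

Suppose $u$ steers $y_0$ to zero, and put $K=1+\sqrt T\|u\|$. By (3), the entire function $Y(s)=1+sU(s)$ vanishes at every $\lambda_k$. It also satisfies
$$Y(0)=1,\qquad|Y(s)|\le K(1+|s|)e^{T(\operatorname{Re}s)_+}.$$
Dividing the bounded function $e^{-sT}Y(s)/(1+s)$ by $\Theta$, we obtain
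$$|Y(s)|\le\sqrt2K|1+s|\,e^{T\operatorname{Re}s}|\Theta(s)|,\qquad\operatorname{Re}s\ge0.$$
Apply the sub-mean value inequality to $\log|Y|$ on the circle $|s|=\delta/\varepsilon$, and use (7) on its right half. This gives
$$0\le\log\frac{CK}\varepsilon+\frac1\varepsilon\Big(\frac{(T-2T_a)\delta}\pi+C\delta^3\Big).$$
The bracket is negative for small $\delta$. Hence $\|u\|\ge e^{c/\varepsilon}$. ∎

## 4. Outflow control: proof of Theorem 1(ii)

Let $a<0$, so that $-A(x)=\int_0^x\sqrt V$. We have $\|\varepsilon\psi_k'\|^2\le E_k$ and $\|\varepsilon^2\psi_k''\|\le C+E_k$. Sobolev's inequality gives
$$\|\psi_k\|_\infty+\|\varepsilon\psi_k'\|_\infty\le C\varepsilon^{-1/2}(1+E_k). \tag{10}$$
We need two estimates of Agmon type, valid for any number of wells. Compare [LL3] for a single well.

**Lemma 8.** Put $E=E_k+\varepsilon\|q\|_\infty$. The following hold uniformly for bounded $E_k$ and $x\in[0,L]$.

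(a) $|\psi_k(x)|\le|\beta_k|\,e^{(d_E(x)+o(1))/\varepsilon}$.

(b) If $V\ge E$ on $(x,L]$, then $|\beta_k|\le e^{(-d_E(x)+o(1))/\varepsilon}$.

*Proof.* Write $\psi=\psi_k$. Then $\varepsilon^2\psi''=Q\psi$ with $V-E\le Q\le V-E+C\varepsilon$. Fix $\gamma\in(0,1)$ and put $\mu=\sqrt{|V-E|+\gamma^2}$, so that $|\mu'|\le C_\gamma$.

(a) Let $\mathcal E=(\varepsilon\psi')^2+\mu^2\psi^2$, so that $\mathcal E(L)=\beta_k^2$. Then
$$\varepsilon|\mathcal E'|\le\Big(\frac{|Q+\mu^2|}\mu+C_\gamma\varepsilon\Big)\mathcal E\le\Big(2\sqrt{(V-E)_+}+\gamma+C_\gamma\varepsilon\Big)\mathcal E .$$
Integrate from $L$ to $x$. Since $\gamma$ is arbitrary, (a) follows.

(b) We may assume $\beta_k<0$. Since $Q\ge0$ on $(x,L]$, we have $\psi\ge0$ and $\psi'\le0$ there. The function $X=-\varepsilon\psi'+\mu\psi$ satisfies $X(L)=|\beta_k|$ and $\psi\le X/\gamma$. Hence
$$-\varepsilon X'\ge\mu X-(\gamma^2+\varepsilon|\mu'|)\psi\ge(\mu-\gamma-C_\gamma\varepsilon)X.$$
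Integrate, and bound $X(x)$ by (10). ∎

### Upper bound

Let $T>2T_a$. By (5) and the definition of $H$, we have $c_k=-H(\lambda_k)\beta_kD(-E_k)$. Thus
$$\|v(T)\|\le N\sum_k|\beta_k|\,D(-E_k)\,e^{-\lambda_kT}\,\|e^{-A/\varepsilon}\psi_k\|. \tag{11}$$
The product formula gives $D(-E_k)\le D(0)e^{\tau\lambda_k}$, and $\tau<T/2$. So the $k$-th term is at most $e^{C/\varepsilon}(1+E_k)e^{-TE_k/2\varepsilon}$. For a large fixed $E^*$, the terms with $E_k>E^*$ therefore sum to at most $e^{\Lambda(T)/\varepsilon}$.

There are $O(1/\varepsilon)$ other terms. For each of them let $E=E_k+\varepsilon\|q\|_\infty\ge m$, and put
$$x_*=\max\{x:V(x)\le E\},\qquad d_*=d_E(x_*).$$
Lemma 8(b) gives $|\beta_k|\le e^{(-d_*+o(1))/\varepsilon}$.

For $x\le x_*$ we have $-A(x)\le J(0)-d_*$. For $x\ge x_*$ we use Lemma 8(a) and the inequality $-A(x)+d_E(x)\le J(0)$. Together these give
$$\|e^{-A/\varepsilon}\psi_k\|\le e^{(J(0)-d_*+o(1))/\varepsilon}.$$
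By (6), the $k$-th term of the sum in (11) is at most
$$\exp\frac{J(0)+J(E)-TE-2d_*+o(1)}\varepsilon .$$

If $x_*<L$, then $E=V(x_*)$ and the numerator is $R(x_*)-TV(x_*)+o(1)$. If $x_*=L$, then $E\ge V(L)$ and $d_*=0$. Since $J'\le T_a<T$, the numerator is then at most $R(L)-TV(L)+o(1)$. With Proposition 7, this proves $\limsup\varepsilon\log\mathcal C\le\Lambda(T)$.

### Lower bound

Let $T>0$ be arbitrary, and take $w_0=\varphi(\cdot,0)$. By (6), $y_0=e^{A/\varepsilon}w_0$ is uniformly bounded. By (2) and (3), any null control satisfies
$$U(\lambda_j)=\frac{D(0)\beta_j}{\alpha_j\lambda_j}.$$

The function $e^{-sT}U(s)$ belongs to $H^2$ and has norm $\|u\|$. Let $\Theta_n$ be the product of the first $n$ factors of $\Theta$. Integrate $e^{-sT}U(s)/((1+s)\Theta_n(s))$ over the imaginary axis. Cauchy's formula and the Cauchy–Schwarz inequality give
$$\Big|\sum_{j\le n}\frac{e^{-\lambda_jT}U(\lambda_j)}{(1+\lambda_j)\Theta_n'(\lambda_j)}\Big|\le\|u\|.$$
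The number $\Theta_n'(\lambda_j)$ has the sign of $\Theta'(\lambda_j)$, which by (5) is the sign of $\alpha_j\beta_j$. So every term is positive. Keeping one term and letting $n\to\infty$, we get
$$\|u\|\ge\frac{D(0)\,D(-E_k)\,\beta_k^2\,e^{-\lambda_kT}}{\lambda_k(1+\lambda_k)}\qquad\text{for every }k. \tag{12}$$

Fix $x_0\in[0,L]$. Let $\chi$ be a rescaled smooth bump with $\|\chi\|=1$, supported in a subinterval of $[0,L]$ of length $\sqrt\varepsilon$ containing $x_0$. Then $\|(P-V(x_0))\chi\|\le C\sqrt\varepsilon$. Hence the indices with $|E_k-V(x_0)|\le2C\sqrt\varepsilon$ carry at least $3/4$ of $\sum_k\langle\chi,\psi_k\rangle^2=1$.

There are $O(1/\varepsilon)$ such indices. For one of them, $|\psi_k|\ge c\sqrt\varepsilon$ somewhere on the support of $\chi$. Lemma 8(a) and the continuity of $d_E(x)$ in $(E,x)$ give
$$|\beta_k|\ge e^{-(d_{V(x_0)}(x_0)+o(1))/\varepsilon}.$$
Inserting this in (12) yields $\liminf\varepsilon\log\mathcal C\ge R(x_0)-TV(x_0)$. Thus $\liminf\varepsilon\log\mathcal C\ge\Lambda(T)$ for all $T>0$.

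### Conclusion

At a point $x_0$ where $V=m$,
$$R(x_0)\ge\int_0^L\big(\sqrt{V+m}-\sqrt{V-m}\big)+\int_0^L\big(\sqrt V-\sqrt{V-m}\big)\ge\int_0^L\frac{3m}{2\sqrt V}=3mT_a.$$
So $\max R/V\ge3T_a$, which lies in the range of the upper bound. Since $\Lambda(T)$ is positive for $T<\max R/V$ and negative for $T>\max R/V$, the proof is complete. ∎

## 5. The critical window: proof of Theorem 2

Let $T=2T_a+\sigma h$ and $a_0=a(0)$. Put
$$K_\varepsilon(\eta)=\frac{e^{-\eta T/h}}{\Theta(\eta/h)},\qquad K_0(\eta)=e^{\eta^3/3-\sigma\eta}.$$
By (7), $K_\varepsilon\to K_0$ locally uniformly. On the rays of $\Gamma_1$, Lemma 6 and (8) give
$$|K_\varepsilon(\eta)|\le\exp\Big((|\sigma|+1)\operatorname{Re}\eta-c\min\big((\operatorname{Re}\eta)^3,\ h^{-1}\operatorname{Re}\eta\big)\Big)\le Ce^{-\operatorname{Re}\eta}. \tag{13}$$

For $\varepsilon\ge0$ define $\mathcal H_\varepsilon:H^2\to L^2(0,\infty)$ by
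$$(\mathcal H_\varepsilon F)(r)=\frac1{2\pi i}\int_{\Gamma_1}e^{-\eta r}K_\varepsilon(\eta)F(\eta)\,d\eta .$$
By dominated convergence,
$$\|\mathcal H_\varepsilon-\mathcal H_0\|\le\int_{\Gamma_1}|K_\varepsilon-K_0|\,|d\eta|\to0.$$

**Step 1: the limit operator.** If $F$ is the Laplace transform of $k\in L^2(0,\infty)$, the contour formula for the Airy function gives
$$(\mathcal H_0F)(r)=\int_0^\infty\operatorname{Ai}(\sigma+r+r')\,k(r')\,dr'.$$
So $\|\mathcal H_0\|=\kappa(\sigma)>0$, and $\mathcal H_0$ is compact.

The right side is an entire function of $r$. Its norm in $L^2(\mathbb R)$ equals $\|k\|$, because the Fourier transform of $\operatorname{Ai}$ has modulus one. For $k\ne0$ it cannot vanish on all of $r<0$, so $\|\mathcal H_0F\|<\|F\|$. By compactness, $\kappa(\sigma)<1$.

**Step 2: the observation.** Take $v,f$ as in (4) with $N=1$. Put $\tilde H(\eta)=h^{-1/2}H(\eta/h)$, which has norm $1$. Formula (9) on $\Gamma_{1/h}$ says that $\sqrt h\,f(T+hr)=(\mathcal H_\varepsilon\tilde H)(r)$. Hence
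$$\|f\|_{L^2(0,T)}^2=1-\|\mathcal H_\varepsilon\tilde H\|^2. \tag{14}$$

We claim that the supremum of $\|\mathcal H_\varepsilon\tilde H\|$ over these $f$ equals $\|\mathcal H_\varepsilon\|$. By Cauchy's theorem, $\mathcal H_\varepsilon\tilde H=0$ whenever $H\in\Theta H^2$. It therefore suffices to show that the functions $\Theta(s)/(\lambda_k-s)$ span a dense subspace of $H^2\ominus\Theta H^2$.

They belong to this space, since $1/(\lambda_k-s)\perp H^2$ on the imaginary axis. Suppose $F\in H^2\ominus\Theta H^2$ is orthogonal to all of them. Then $\Theta\bar F$ is the boundary value of an $H^2$ function that vanishes at every $\lambda_k$. Dividing by $\Theta$ gives $\bar F\in H^2$, so $F=0$. This proves the claim.

**Step 3: the state.** Write $x=a_0hr$. Put $Q_\varepsilon(r,\eta)=e^{-A(x)/\varepsilon}\varphi(x,\varepsilon\eta/h)$, and extend $Q_\varepsilon$ and $v$ by zero for $x>L$. By (9),
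$$\sqrt h\,v(T,a_0hr)=\frac1{2\pi i}\int_{\Gamma_1}Q_\varepsilon(r,\eta)K_\varepsilon(\eta)\tilde H(\eta)\,d\eta .$$

Let $\eta$ lie in a bounded part of $\Gamma_1$. Lemma 5 and the expansion $\rho-\sqrt V=-z/a+O(|z|^2)$ give
$$|Q_\varepsilon(r,\eta)|\le Ce^{-cr},\qquad Q_\varepsilon(r,\eta)\to e^{-\eta r}/a_0\quad(r>0).$$
On the rays, Lemma 6, (6), (8) and the computation in (13) give
$$|Q_\varepsilon K_\varepsilon|\le Ce^{-\tau(x)/h}e^{-\operatorname{Re}\eta}\le Ce^{-cr}e^{-\operatorname{Re}\eta}.$$
By dominated convergence,
$$\int_{\Gamma_1}\big\|Q_\varepsilon K_\varepsilon-a_0^{-1}e^{-\eta r}K_0\big\|_{L^2(dr)}\,|d\eta|\to0.$$
Since $|\tilde H|\le1$ on $\Gamma_1$, it follows that, uniformly in $f$,
$$\|v(T)\|^2=a_0^{-1}\|\mathcal H_\varepsilon\tilde H\|^2+o(1).$$
Divide by (14) and take the supremum over $f$. Since $\|\mathcal H_\varepsilon\|\to\kappa(\sigma)<1$, Theorem 2 follows. ∎

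## 6. Two controls: proof of Theorem 3

By scaling and reflection we may take $L=M=1$. Put $T_*=1+2/\pi$.

### A harmonic function

The function $e^{(\zeta x-zt)/\varepsilon}$ solves the equation when $z=\zeta-\zeta^2$. Thus $1-2\zeta=\sqrt{1-4z}$ is the square-root variable of [BCH]. Set
$$\zeta=\frac{1-\cos\vartheta+\sin\vartheta}2,\qquad\text{so that}\quad z=\frac{\sin2\vartheta}4,\qquad\text{and define}\quad\Phi=\frac\vartheta\pi+\frac{\sin\vartheta}2 .$$
We have $1-2\zeta=\sqrt2\sin(\pi/4-\vartheta)$. So $\vartheta\mapsto\zeta$ maps the strip $0<\operatorname{Re}\vartheta<\pi/2$ conformally onto
$$\Omega=\{\zeta:\operatorname{Re}z>0\},$$
the region between the two branches of a hyperbola. For $\vartheta=\vartheta_1+i\vartheta_2$,
$$\operatorname{Re}\zeta=\frac{1-(\cos\vartheta_1-\sin\vartheta_1)\cosh\vartheta_2}2,\qquad\operatorname{Re}z=\frac{\sin2\vartheta_1\cosh2\vartheta_2}4,$$
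$$\operatorname{Re}\Phi=\frac{\vartheta_1}\pi+\frac{\sin\vartheta_1\cosh\vartheta_2}2 .$$

We use three properties of $\Phi$:
$$\operatorname{Re}\Phi=(\operatorname{Re}\zeta)_+\quad\text{on }\partial\Omega, \tag{15}$$
$$Tz-\Phi=\tfrac12(T-T_*)\vartheta+O(|\vartheta|^3)\quad\text{as }\vartheta\to0, \tag{16}$$
$$\operatorname{Re}\Phi\le\frac{T_*}{(1-2\delta)^2}\operatorname{Re}z\quad\text{on the line }\operatorname{Re}\zeta=\delta\in(0,\tfrac12). \tag{17}$$

The first two are read off from the formulas. For (17), note that $\operatorname{Re}z=\delta-\delta^2+(\operatorname{Im}\zeta)^2$ on the line, so the line lies in $\Omega$. On it, $\cos\vartheta_1\cosh\vartheta_2\ge1-2\delta$. Using $\vartheta_1\le\tan\vartheta_1$ and $\cosh2\vartheta_2\ge\cosh^2\vartheta_2$, we get
$$\frac{\operatorname{Re}\Phi}{\operatorname{Re}z}\le\frac{2/\pi}{(\cos\vartheta_1\cosh\vartheta_2)^2}+\frac1{\cos\vartheta_1\cosh\vartheta_2}\le\frac{T_*}{(1-2\delta)^2}.$$

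We also use the Phragmén–Lindelöf principle in the following form. A function holomorphic in $\Omega$, continuous on $\bar\Omega$ and $O(e^{B|\zeta|})$ for some $B$ is bounded by its supremum on $\partial\Omega$. Indeed, $|\zeta|\le Ce^{|\vartheta_2|}$, while the critical growth in a strip of width $\pi/2$ is $\exp(e^{2|\vartheta_2|})$. Note also that $|\Phi|\le C(1+|\zeta|)$.

### Lower bound

Let $T<T_*$, and suppose $(u_0,u_1)$ steers $y_0=1$ to zero. Put
$$Y_j(s)=1+s\int_0^Te^{st}u_j(t)\,dt,\qquad K=1+\|u_0\|+\|u_1\|.$$
Here $E_k=\frac14+\varepsilon^2\pi^2k^2$ and $\beta_k=(-1)^k\alpha_k$. By (2), the coefficients $w_k=\langle w,\psi_k\rangle$ satisfy
$$w_k'+\lambda_kw_k=\alpha_k\big(u_0-(-1)^ke^{-1/2\varepsilon}u_1\big).$$
Since $y=1$ is a stationary solution, $\lambda_kw_k(0)=\alpha_k(1-(-1)^ke^{-1/2\varepsilon})$. So $w_k(T)=0$ means
$$Y_0(\lambda_k)=(-1)^ke^{-1/2\varepsilon}Y_1(\lambda_k).$$

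Define
$$X(\zeta)=(1-2\zeta)\,\frac{Y_0(z/\varepsilon)-e^{(\zeta-1)/\varepsilon}Y_1(z/\varepsilon)}{1-e^{(2\zeta-1)/\varepsilon}}.$$
The denominator has simple zeros at $\zeta=\frac12+i\pi k\varepsilon$, $k\in\mathbb Z$. The moment conditions cancel those with $k\ne0$, and the factor $1-2\zeta$ cancels the remaining one. So $X$ is entire, and $X(0)=1$.

If $\operatorname{Re}z\le0$, then $\operatorname{Re}\zeta\le0$ or $\operatorname{Re}\zeta\ge1$. In both cases the formula gives
$$|X(\zeta)|\le CK\varepsilon^{-1}(1+|\zeta|)^3e^{-(\operatorname{Re}\zeta)_+/\varepsilon}. \tag{18}$$

For fixed $\varepsilon$, the function $Xe^{-Tz/\varepsilon}$ is $O(e^{B|\zeta|})$ in $\Omega$ for some $B$. This is clear outside the discs of radius $\varepsilon$ about the zeros of the denominator, and it follows inside them by the maximum principle.

Since $-1\notin\bar\Omega$, we can apply Phragmén–Lindelöf to $Xe^{(\Phi-Tz)/\varepsilon}(1+\zeta)^{-3}$. By (15) and (18),
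$$|X(\zeta)|\le CK\varepsilon^{-1}(1+|\zeta|)^3e^{\operatorname{Re}(Tz-\Phi)/\varepsilon}\quad\text{in }\Omega. \tag{19}$$

Apply the sub-mean value inequality to $\log|X(\zeta(\vartheta))|$ on a small circle $|\vartheta|=\delta$. Use (18) on its left half, and (19) with (16) on its right half. This gives
$$0\le\log\frac{CK}\varepsilon+\frac1\varepsilon\Big(\frac{(T-T_*)\delta}{2\pi}+C\delta^3\Big).$$
Taking $\delta$ small, we obtain $K\ge e^{c/\varepsilon}$.

### Upper bound

Let $T>T_1>T_*$. Let $v$ be a real finite sum as in (4). It solves $v_t=\varepsilon v_{xx}+v_x$ with Dirichlet conditions. Put
$$f_j(t)=\varepsilon v_x(t,j),\qquad\mathcal O=\sum_{j=0,1}\|f_j\|_{L^2(0,T)},\qquad\mathcal N=\sum_{j=0,1}\|f_j\|_{L^1(0,\infty)}.$$
By duality it suffices to prove $\|v(T)\|\le C\mathcal O$.

**Step 1: the initial datum.** Let $\hat v(\zeta)=\int_0^1v(0,x)e^{\zeta x/\varepsilon}dx$. Multiply the equation by $e^{(\zeta x+zt)/\varepsilon}$ and integrate. This gives the global relation of Fokas [F]:
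$$\hat v(\zeta)=\int_0^\infty e^{zt/\varepsilon}\big(f_0(t)-e^{\zeta/\varepsilon}f_1(t)\big)dt,\qquad\operatorname{Re}z\le0.$$
So $|\hat v|\le\mathcal Ne^{(\operatorname{Re}\zeta)_+/\varepsilon}$ on $\partial\Omega$. The function $\hat v$ is entire of exponential type. By (15) and Phragmén–Lindelöf,
$$|\hat v|\le\mathcal Ne^{\operatorname{Re}\Phi/\varepsilon}\quad\text{in }\Omega.$$

**Step 2: the free evolution.** Let $W$ solve the same equation on $\mathbb R$, with initial datum $v(0)$ extended by zero. Choose $\delta\in(0,\frac12)$ such that $T_*/(1-2\delta)^2<T_1$. Fourier inversion gives
$$W(T_1,x)=\frac1{2\pi\varepsilon}\int_{\mathbb R}e^{-(\zeta x+zT_1)/\varepsilon}\,\hat v(\zeta)\,d\xi,\qquad\zeta=\delta+i\xi.$$
Here $\operatorname{Re}z=\delta-\delta^2+\xi^2$. Step 1 and (17) therefore give $|W(T_1,x)|\le\mathcal Ne^{-c/\varepsilon}$ for $x\ge0$.

**Step 3: the boundary sources.** Extend $v$ by zero. Then $Z=v-W$ has zero initial datum and solves
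$$Z_t=\varepsilon Z_{xx}+Z_x-f_0\,\delta_{x=0}+f_1\,\delta_{x=1}.$$
Its Fourier transform at time $T_1$ is
$$-g_0(\varepsilon k^2-ik)+e^{-ik}g_1(\varepsilon k^2-ik),\qquad g_j(s)=\int_0^{T_1}e^{-st}f_j(T_1-t)\,dt .$$
The maximal inequality in $H^2$ gives $\|Z(T_1)\|\le C\mathcal O$. Together with Step 2,
$$\|v(T_1)\|\le\mathcal Ne^{-c/\varepsilon}+C\mathcal O. \tag{20}$$

**Step 4: absorption.** Integration by parts gives
$$\frac d{dt}\int e^xv^2+2\varepsilon\int e^xv_x^2+(1-\varepsilon)\int e^xv^2=0,$$
$$\frac d{dt}\|v_x\|^2+\varepsilon\|v_{xx}\|^2\le\varepsilon^{-1}\|v_x\|^2 .$$
For $n\ge0$, the first relation yields
$$\int_{T_1+n}^\infty\|v_x\|^2dt\le C\varepsilon^{-1}e^{-n/2}\|v(T_1)\|^2.$$
Integrate the second from a time in $(T_1+n,T+n)$ at which $\|v_x\|^2$ is at most its mean over that interval. This gives
$$\int_{T+n}^\infty\|v_{xx}\|^2dt\le C\varepsilon^{-3}e^{-n/2}\|v(T_1)\|^2.$$
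By Rolle's theorem $v_x(t,\cdot)$ vanishes somewhere, so $|f_j|\le\varepsilon\|v_{xx}\|$. Summing over unit time intervals, we get
$$\mathcal N\le C\mathcal O+C\varepsilon^{-1/2}\|v(T_1)\|.$$
Insert this in (20) and absorb the last term. We obtain $\|v(T)\|\le\|v(T_1)\|\le C\mathcal O$. ∎

## 7. Interior control: proof of Corollary 4

**(a)** Let $I_1,\dots,I_n$ be the uncontrolled intervals, so that $T_{\rm GCC}=\max_j|I_j|/|M|$.

Suppose $T<T_*T_{\rm GCC}$. Let $y_0$ be the indicator function of a longest $I_j$, and let $F$ be a null control. By the energy inequality, the traces of $y$ at the ends of $I_j$ have $L^2(0,T)$ norms at most $C\varepsilon^{-1/2}(1+\|F\|)$. These traces steer $1$ to zero on $I_j$. By Theorem 3, $\|F\|\ge e^{c/\varepsilon}$.

Suppose $T>T_*T_{\rm GCC}$. Enlarge the $I_j$ to disjoint open intervals $I_j'$ with $T>T_*|I_j'|/|M|$. Theorem 3 gives solutions $y^j$ on $I_j'$ that go from $y_0$ to $0$, with boundary values of norm at most $C\|y_0\|$.

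By the maximum principle, the boundary values act on $y^j(\cdot,x)$ by convolution with nonnegative kernels of mass at most one. Hence $\|y^j\|_{L^2_{t,x}}\le C\|y_0\|$. The local energy inequality then bounds $\sqrt\varepsilon\,y^j_x$ in $L^2_{t,x}$ on compact subsets of $I_j'$.

Choose $\chi_j\in C_c^\infty(I_j')$ equal to $1$ near $I_j$. Choose a smooth $\chi_0$ that vanishes near every $I_j$ and equals $1$ on the support of $1-\sum_{j\ge1}\chi_j$. Let $\tilde y$ be the uncontrolled solution with datum $(1-\sum_{j\ge1}\chi_j)y_0$. Then
$$y=\sum_{j\ge1}\chi_jy^j+(1-t/T)\chi_0\tilde y$$
goes from $y_0$ to $0$. Its source term is supported in $\omega$. It is a combination, with bounded coefficients, of $\tilde y$, $\varepsilon\tilde y_x$, and the restrictions of $y^j$ and $\varepsilon y^j_x$ to $\operatorname{supp}\chi_j$. So its norm is at most $C\|y_0\|$.

**(b)** For a slab, choose coordinates $(x_1,x')$ with $x_1$ normal to it. The tangential semigroup $S(t)=e^{t(\varepsilon\Delta'-M'\cdot\nabla')}$ is a contraction and commutes with all operations in $x_1$.

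Apply the one-dimensional control operator for each $x'$, and then apply $S(t)$. This produces a null control with no larger cost. Conversely, test observability on products $v_1(t,x_1)\,S(t)^*\chi(x')$, with $\hat\chi$ concentrating at the origin. This shows that the cost is no smaller than in one dimension. So (a) gives the equality for slabs.

Let $K$ be a convex body. Then $T_{\rm GCC}=\max\{t:tM\in K-K\}$. Let $\nu$ be the outer unit normal of a supporting hyperplane of $K-K$ at the point $T_{\rm GCC}M$. The width of $K$ in the direction $\nu$ is $T_{\rm GCC}\,M\cdot\nu>0$. So $K$ lies in a slab with the same value of $T_{\rm GCC}$. A control supported outside this slab is supported outside $K$, which proves the upper bound. ∎
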